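# Simplicity, factoriality and selflessness of free orthogonal quantum groups, with a dynamical extension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for every $N\ge3$ and every admissible matrix $F$, the reduced C\*-algebra of $O_F^+$ is simple and its von Neumann algebra is a full factor. This confirms an expectation of Vaes and Vergnioux. The C\*-algebra is moreover selfless. It therefore has stable rank one and strict comparison in the Kac case, and is purely infinite otherwise. The same holds for quantum automorphism groups of $\delta$-forms in dimension at least $5$, including $S_5^+,S_6^+,S_7^+$. The proof works for Timmermann's free orthogonal dynamical quantum groups with standard parameters, for which we characterize simplicity.

## 1. Introduction

For a compact quantum group $\mathbb G$ with Haar state $h$, let $C_r(\mathbb G)\subset L^\infty(\mathbb G)$ be the algebras generated in the GNS representation. We consider two families.

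* The free orthogonal quantum group $O_F^+$, for $F\in GL_N(\mathbb C)$ with $F\bar F=\pm1$, is generated by the entries of a unitary $u=F\bar uF^{-1}$.
* The quantum automorphism group $\mathrm{Aut}^+(\mathsf B,\varphi)$ is attached to $\mathsf B=\bigoplus_kM_{n_k}(\mathbb C)$ and a $\delta$-form, that is, a faithful state $\varphi=\bigoplus_k\mathrm{Tr}(Q_k\,\cdot)$ with $\mathrm{Tr}\,Q_k^{-1}=\delta^2$ for all $k$. For $\mathsf B=\mathbb C^N$ it is $S_N^+$.

### Previous results

For the free unitary quantum groups, simplicity is due to Banica [Ba2] and factoriality to Vaes [DFY, Appendix].

For $O_F^+$ with $N\geq 3$, Vaes and Vergnioux [VV] proved that $L^\infty(O_F^+)$ is a full factor if $\sqrt5\|F\|^2\le\mathrm{Tr}\,F^*F$, and that $C_r(O_F^+)$ is simple if $8\|F\|^8\le3\,\mathrm{Tr}\,F^*F$. They stated their belief that both conditions are superfluous. For $F^*F=\mathrm{diag}(\lambda,1,\lambda^{-1})$ with $\lambda\geq1$, the conditions require $\lambda<1.4$ and $\lambda<1.04$ respectively.

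Brannan [Br] proved the analogous results for $\mathrm{Aut}^+(\mathsf B,\varphi)$ when $\varphi$ is tracial and $\dim\mathsf B\ge8$.

Following Robert [Ro], $(A,h)$ is *selfless* if $A\neq\mathbb C$ and the diagonal embedding into a norm ultrapower $A^\omega$ extends to a state-preserving embedding of the reduced free product $(A,h)*(A,h)$. Selflessness is known for reduced free group C\*-algebras [AGKP], for many other groups [Oz], and for $C_r(U_N^+)$ [HKPR]. To my knowledge it was not known for any member of the two families above.

### New results

**Theorem A.** *Let $\mathbb G=O_F^+$ with $N\ge3$, or $\mathbb G=\mathrm{Aut}^+(\mathsf B,\varphi)$ with $\dim\mathsf B\ge5$.*

1. *$C_r(\mathbb G)$ is simple, and $h$ is the only KMS state for its modular group.*
2. *$(C_r(\mathbb G),h)$ is selfless. If $h$ is tracial, $C_r(\mathbb G)$ has stable rank one and strict comparison. Otherwise it is purely infinite.*
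3. *$L^\infty(\mathbb G)$ is a full, non-injective factor, and the centralizer of $h$ has trivial relative commutant.*
4. *Let $\Lambda\subset\mathbb R_{>0}$ be the closed subgroup generated by the ratios of eigenvalues of $F^*F$, respectively of each $Q_k$. The factor has type $\mathrm{II}_1$, $\mathrm{III}_\lambda$ or $\mathrm{III}_1$ according as $\Lambda$ is $\{1\}$, $\lambda^{\mathbb Z}$ or $\mathbb R_{>0}$.*

The size restrictions are sharp. In the remaining cases $\mathbb G$ is coamenable, so $C_r(\mathbb G)$ has a character.

We next describe the dynamical quantum groups of [Ti]. Let a group $\Gamma$ act on a compact Hausdorff space $X$, and put $B=C(X)$. Fix an involution $i\mapsto\bar i$ of $\{1,\dots,N\}$ and $\nabla=\mathrm{diag}(\gamma_1,\dots,\gamma_N)$ with $\gamma_{\bar i}=\gamma_i^{-1}$. Call $F\in GL_N(B)$ *standard* if its only nonzero entries are real functions $F_{\bar ii}=a_i$ with
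$$a_i\,\gamma_i(a_{\bar i})=\tau\in\{\pm1\},\qquad\sum_ia_i^2=\delta\in\mathbb R .$$
Then $A^B_{\mathrm o}(\nabla,F,F)$ is generated by commuting copies $r(B),s(B)$ of $B$ and the entries of a unitary $v$, subject to
$$v_{ij}\,r(b)s(b')=r(\gamma_ib)s(\gamma_jb')\,v_{ij},\qquad v_{ij}^*=v_{\bar i\bar j}\,s(a_j)r(a_i)^{-1}.$$
These relations force $r(\sum a_i^2)=s(\sum a_i^2)$, so constancy of $\delta$ is necessary for $B\otimes B$ to embed. When $X$ is a point, standard matrices give every $O_F^+$ [BDV, §5].

In §2 we construct the reduced C\*-algebra $A$, its faithful Haar expectation $E:A\to D=C(X\times X)$, and a subalgebra $A_0$ that commutes with $D$ and centralizes $E$.

**Theorem B.** *Let $F$ be standard and $N\ge3$. For every $z\in A$,*
$$E(z)\in\overline{\mathrm{conv}}\{wzw^*:w\in A_0\text{ unitary}\}.$$
*Let $\Gamma_\nabla\subset\Gamma\times\Gamma$ be generated by the pairs $(\gamma_i,\gamma_j)$. Then every nonzero closed ideal of $A$ meets $D$ nontrivially, the centre of $A$ is $D^{\Gamma_\nabla}$, and $A$ is simple if and only if $\Gamma_\nabla$ acts minimally on $X\times X$.*

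Both theorems follow from one statement. In the setting of Theorem A, read $A=C_r(\mathbb G)$, $D=\mathbb C$ and $E=h$.

**Theorem C.** *There are a C\*-algebra $\mathcal C\supset A$ with the same unit and a bounded sequence $T_k\in\mathcal C$ such that $T_k+T_k^*\in A_0$ and*
$$\|T_k^*zT_k-E(z)\|\to0\qquad(z\in A).$$

The use of such isometries to prove selflessness is due to Ozawa [Oz], building on [HP]. The difficulty here is that there are no group-like unitaries from which to build them. We use long, non-unitary matrix coefficients instead. These give a limit $\psi(z)b$ in place of $E(z)$, for a positive map $\psi$ and a positive element $b$ (§5). We then show that $b$ generates $A_0$ as an ideal (§6), which lets us remove it.

**Conventions.** We write $|Z|^2=Z^*Z$. Positive constants $c,C$ depend only on the data above unless indicated, and may change from line to line.

## 2. A common framework

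### 2.1 Weighted graphs

As in [DT], we use a graph with vertex set $X$ and oriented edges $e$ from $o(e)$ to $t(e)$. It has an involution $e\mapsto\bar e$ exchanging $o$ and $t$, possibly with fixed points, and real weights satisfying
$$a_ea_{\bar e}=\tau,\qquad\sum_{o(e)=x}a_e^2=\delta .$$
Thus $\delta^{-1}\le a_e^2\le\delta$. Edges carry labels from a finite set, and we distinguish a subset $X_0\subset X$. There are two cases.

**(O)** For standard $F$ with $N\ge3$, there is an edge with label $i$ and weight $a_i(x)$ from $x$ to $\gamma_i^{-1}x$. Its reverse has label $\bar i$. Put $X_0=X$.

**(S)** For $(\mathsf B,\varphi)$ with $\dim\mathsf B\ge5$, take the $Q_k$ diagonal. The vertices are a centre $*$ and one leaf for each $k$. Each diagonal entry $\lambda_e$ of $Q_k$ gives an edge $e$ from $*$ to $k$, with $a_e=(\delta\lambda_e)^{1/2}=a_{\bar e}^{-1}$. Each edge is its own label. Put $\tau=1$ and $X_0=\{*\}$. The centre has degree at least $3$.

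**Lemma 2.1.** *We have $\delta=q+q^{-1}$ with $0<q<1$. In case (O), $q\max_ea_e^2<1-q^2$. In case (S), $\delta^2\ge5$, and $qa_e^2<1$ unless $e$ starts at a leaf of degree one.*

*Proof.* In case (O) let $M=\max a_e^2\ge1$. All squared weights are at least $1/M$, so $\delta\ge M+2/M$. Hence $\delta>2$ and $M<q^{-1}$. Then $M<\delta-2q=q^{-1}-q$.

In case (S), summing $n_k^2\le\delta^2\,\mathrm{Tr}\,Q_k$ gives $\delta^2\ge\dim\mathsf B$. An edge ending at a leaf of degree one has $a_e^2=1/\delta$. For any other leaf, let $M$ be the largest squared weight of an edge to or from it. If $M$ is attained at an edge leaving $*$, then $M+1/M<\delta$ because $*$ has degree at least $3$. Otherwise every edge leaving the leaf has squared weight greater than $1/M$, and again $M+1/M<\delta$. So $M<q^{-1}$. ∎

For a path $\mu=e_1\cdots e_m$ put $|\mu|=m$, $\bar\mu=\bar e_m\cdots\bar e_1$ and $a_\mu=\prod a_{e_i}$. Vertices are paths of length zero. A *backtrack* is a subpath $e\bar e$. A path is *neutral* if successive deletion of backtracks reduces it to a vertex. In that case $a_\mu=\tau^{|\mu|/2}$.

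Take the paths as an orthonormal basis of a Hilbert space, and extend concatenation bilinearly. Let $\partial_\kappa$ be the adjoint of $\zeta\mapsto\kappa\zeta$, and let $1_x$ project onto the paths starting at $x$.

For operators $Z_e$ write $Z_\mu=Z_{e_1}\cdots Z_{e_m}$ and $Z(\zeta)=\sum_\mu\zeta(\mu)Z_\mu$, and similarly with two indices. We use this notation for finitely supported vectors and also for *fields*. A field is a function on paths of fixed length which, for each label word, depends continuously on the initial vertex. The resulting sums converge strongly, because a path is determined by its label word and either endpoint. A label word $I$ is identified with its indicator field.

### 2.2 The reduced algebra

Let $\cap_i$ delete $e_ie_{i+1}$ and multiply by $a_{e_i}$ if $e_{i+1}=\bar e_i$, and let it be zero otherwise. In length $m$, put $H_m=\bigcap_i\ker\cap_i$. This space is invariant under reversal and under multiplication by $a^{\pm1}:\mu\mapsto a_\mu^{\pm1}$. The operators $\cap_i^*\cap_i$ satisfy the Temperley–Lieb relations, and the projection $p_m$ onto $H_m$ is the Jones–Wenzl projection.

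Put $[m]=(q^{-m}-q^m)/(q^{-1}-q)$ and $\phi_m=[m]/[m+1]$. Then $\phi_{m+1}=(\delta-\phi_m)^{-1}$ and $\phi_m\to q$. Define $\ell_e\zeta=p_{m+1}(e\zeta)$ for $\zeta\in H_m$, so that $\ell_e^*=\partial_e$. On $H_m$,
$$\sum_{o(e)=x}\ell_e\ell_e^*=1_x\ \ (m\ge1),\qquad\sum_{o(e)=x}a_e\ell_e\ell_{\bar e}=0,\qquad\ell_e^*\ell_f+\phi_ma_ea_f\ell_{\bar e}\ell_{\bar f}^*=\delta_{ef}1_{t(e)}.\tag{2.1}$$
The last identity is Wenzl's recursion
$$p_{m+1}=1\otimes p_m-\phi_m(1\otimes p_m)\cap_1^*\cap_1(1\otimes p_m).$$
For one vertex these relations appear in [HN]. They imply $\phi_{m+1}\sum_{o(e)=x}a_e^2\ell_{\bar e}^*\ell_{\bar e}=1_x$ on $H_m$.

Let $\mathcal H=\bigoplus_mH_m\otimes H_m$, $1_{xy}=1_x\otimes1_y$ and $\Omega_{xy}=x\otimes y$. Define $V_{ef}=\phi_{m+1}^{1/2}\,\ell_e\otimes\ell_f$ on level $m$, and
$$u_{ef}=a_e^{-1}V_{ef}+\tau a_fV_{\bar e\bar f}^*.$$
Then $u_{ef}=1_{o(e)o(f)}u_{ef}1_{t(e)t(f)}$. Substituting (2.1) gives
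$$u_{ef}^*=\frac{a_f}{a_e}u_{\bar e\bar f},\qquad\sum_{o(f)=y}u_{ef}u_{e'f}^*=\delta_{ee'}1_{o(e)y},\qquad\sum_{t(e)=x}u_{ef}^*u_{ef'}=\delta_{ff'}1_{xt(f)}.\tag{2.2}$$
In both sums the mixed terms vanish by the second relation of (2.1), and the other terms combine by the third.

If $\zeta\in H_m$ ends at $x$, and $\zeta'$ is any vector of length $m$ ending at $y$, then
$$u(\zeta,\zeta')\Omega_{xy}=[m+1]^{-1/2}\,(a^{-1}\zeta)\otimes p_m\zeta'.\tag{2.3}$$
Indeed, in a term containing some $V^*$, the rightmost one either kills $\Omega_{xy}$ or applies some $\cap_i$ to $a^{-1}\zeta$.

Let $D=C(X_0\times X_0)$ act through the projections $1_{xy}$. Let $A$ be the closed span of the elements $d\,u(I,J)$, where $d\in D$ and $I,J$ label paths of equal length with endpoints in $X_0$. Let $A_0$ be the closed span of those with $I,J$ neutral. These are C\*-algebras with the same unit, and $A_0$ commutes with $D$. Let $h_{xy}$ be the vector state of $\Omega_{xy}$, and put $E(z)(x,y)=h_{xy}(z)$.

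**Lemma 2.2.** *$E$ is a faithful conditional expectation onto $D$. For $z$ in the closed span of the $u_{\mu\nu}$,*
$$h_{o(\mu)o(\nu)}(u_{\mu\nu}z)=a_\mu^2a_\nu^2\,h_{t(\mu)t(\nu)}(zu_{\mu\nu}).\tag{2.4}$$
*In particular $E(z'z)=E(zz')$ for $z'\in A_0$ and $z\in A$.*

*Proof.* By (2.1), $h_{xy}(u(I,J))$ is a polynomial in the weights near $x$ and $y$. So $E(A)\subset D$.

Let $\mathcal U_m$ be spanned by the $u(\zeta,\zeta')$ with finitely supported $\zeta,\zeta'\in H_m$. By (2.2), $\mathcal U_m^*=\mathcal U_m$, and
$$u(\cap_i^*\zeta,\zeta')=u(\zeta,\cap_i\zeta'),\qquad u(\zeta,\cap_i^*\zeta')=u(\cap_i\zeta,\zeta').$$
By induction on length, the $\mathcal U_m$ span all $u_{\mu\nu}$.

It suffices to prove (2.4) for $u_{ef}$ and $z\in\mathcal U_m$. By (2.3), both sides vanish unless $m=1$. For $m=1$ use
$$u_{ef}\Omega_{t(e)t(f)}=\delta^{-1/2}a_e^{-1}\,e\otimes f,\qquad u_{ef}^*\Omega_{o(e)o(f)}=\delta^{-1/2}\tau a_f\,\bar e\otimes\bar f.$$

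If $E(z^*z)=0$, then $z$ kills every $\Omega_{xy}$. By (2.4), $\|zu_{\mu\nu}\Omega_{t(\mu)t(\nu)}\|^2$ is a multiple of $h_{o(\mu)o(\nu)}(u_{\mu\nu}u_{\mu\nu}^*z^*z)=0$. These vectors are total by (2.3), so $z=0$. ∎

In case (O), the operators $v_{ij}=u(i,j)$ satisfy the relations of $A_{\mathrm o}^B(\nabla,F,F)$. The expectation $E$ is determined by vanishing on the coefficients of the subcorepresentations $H_m$, $m\ge1$. This is what we mean by the Haar expectation, and $A$ is the associated reduced algebra. If $X$ is a point, the $H_m$ are the irreducible representations of $O_F^+$ [Ba1]. Hence $(A,E)=(C_r(O_F^+),h)$.

In case (S), identify the loop $e\bar f$ at $*$ with the normalized matrix unit $\lambda_f^{-1/2}\mathsf e_{ef}\in L^2(\mathsf B,\varphi)$. The unit and multiplication of $\mathsf B$ become $\delta^{-1/2}\cap_1^*$ and $\delta^{1/2}\cap_2$. The unitary $(u_{\mu\nu})$, indexed by these loops, intertwines both maps. These are the defining relations of $\mathrm{Aut}^+(\mathsf B,\varphi)$, whose irreducible representations are the spaces $1_*H_{2m}$ [Ba3]. So again $(A,E)=(C_r(\mathbb G),h)$.

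### 2.3 Blocks

**Lemma 2.3.** *There are an even integer $L$, a set $K$ of labels, and fields $\xi,\eta_0,\eta_1$ of length $L$, called blocks, such that at each $x\in X_0$:*

1. *they are real orthonormal vectors in $H_L$, invariant under reversal and supported on neutral loops;*
2. *each path in $\xi$ starts with a label in $K$, and no path in $\eta_0$ or $\eta_1$ does;*
3. *each path in $\xi$ or $\eta_0$ has exactly one backtrack, at its midpoint.*

*Proof.* For distinct edges with the same origin, put
$$[e,f]=\frac{a_f\,e\bar e-a_e\,f\bar f}{\sqrt{a_e^2+a_f^2}}\in H_2 .$$
The following choices have the three properties.

**(O)** For $i=1,2,3$ choose distinct labels $j,j'\ne\bar i$ and form $i\,[j,j']\,\bar i$. Call these fields $\xi,\eta_0,\eta_1$, and put $K=\{1\}$.

**(S1)** Suppose $\mathsf B$ is commutative. Choose distinct edges $e_1,\dots,e_5$ leaving $*$. Put $\xi=[e_1,e_2]$ and $K=\{e_1,e_2\}$. Let $\eta_0,\eta_1$ be a real orthonormal basis of the span of $[e_3,e_4]$ and $[e_4,e_5]$.

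**(S2)** Otherwise choose distinct edges $e_1,e_2,e_3$ leaving $*$, with $t(e_1)=t(e_2)$ and $a_{e_2}\le a_{e_1}$. Put
$$\kappa=e_1\bar e_2,\qquad\beta_k=\kappa^k[e_1,e_3]\bar\kappa^k,\qquad\beta_k'=\bar\kappa^k[e_2,e_3]\kappa^k.$$
Take $\xi=\beta_4$, $\eta_0=\beta_4'$, $\eta_1=\beta_1'\beta_1\beta_1'$ and $K=\{e_1\}$. All three have length $18$, and their supports are disjoint. ∎

An *alternating product* is a concatenation of blocks in which $\xi$ alternates with members of $\{\eta_0,\eta_1\}$. No backtrack occurs at a junction. An alternating product of length $m$ is therefore a unit vector in $H_m$ at each $x\in X_0$.

## 3. The model at infinity

Fix a free ultrafilter $\omega$ on $\mathbb N$ containing $L\mathbb N$. Form the direct sum of Hilbert space ultraproducts
$$\mathcal K=\bigoplus_{x,y\in X}\ \bigoplus_{k,l\in\mathbb Z}\ \prod_{m\to\omega}\big(1_xH_{m+k}\otimes1_yH_{m+l}\big).$$
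The part $\mathcal K_0$ with $k=l$ and $x,y\in X_0$ is an $A$-invariant subspace of the ultrapower of $\mathcal H$.

**Lemma 3.1.** *$A$ acts faithfully on $\mathcal K_0$.*

*Proof.* Let $x,y\in X_0$, and let $\zeta$ be an alternating product at $x$ of length $m$. By (2.2), $\sum_{o(\nu)=y}u(\zeta,\nu)u(\zeta,\nu)^*=1_{xy}$. So (2.4) gives
$$h_{xy}(z)=\sum_{o(\nu)=y}a_\nu^2\,h_{x\,t(\nu)}\big(u(\zeta,\nu)^*z\,u(\zeta,\nu)\big).$$
By (2.3), this is a convex combination of vector states from $1_xH_m\otimes1_yH_m$. If $z$ vanishes on $\mathcal K_0$, letting $m\to\omega$ gives $h_{xy}(z^*z)=0$. Hence $z=0$. ∎

Let $S_e$ and $S_e'$ be the operators on $\mathcal K$ induced by $\ell_e\otimes1$ and $1\otimes\ell_e$. A prime on an operator always refers to the second leg. Operators on different legs commute, as do their adjoints. Put $R_e=a_eS_{\bar e}^*$. Then (2.1) becomes
$$\sum_{o(e)=x}S_eS_e^*=1_x,\qquad\sum_{o(e)=x}a_eS_eS_{\bar e}=0,\qquad S_e^*S_f+qR_e^*R_f=\delta_{ef}1_{t(e)}.\tag{3.1}$$
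Consequently
$$q\sum_{t(e)=x}a_e^{-2}S_e^*S_e=1_x,\qquad R_eS_f=a_e\delta_{\bar ef}1_{o(e)}-\tau q\,S_eR_f.\tag{3.2}$$
The normalized generators $Y_{ef}=q^{-1/2}a_eu_{ef}$ act as
$$Y_{ef}=S_eS_f'+\tau R_eR_f'.$$

Let $\mathcal C\subset B(\mathcal K_0)$ be the closed span of the *monomials*
$$d\,S(I)S(J)^*S'(I')S'(J')^*,\qquad d\in D,\quad|I|-|J|=|I'|-|J'|,$$
where all four label words start in $X_0$. By (3.1), this is a C\*-algebra containing $A$.

For a word $\epsilon\in\{S,R\}^m$, put $W_\epsilon(e_1\cdots e_m)=(\epsilon_1)_{e_1}\cdots(\epsilon_m)_{e_m}$. Write $W_r$ when $\epsilon=S^{m-r}R^r$, so that
$$W_r(\zeta)=\sum_{|\mu|=m-r,\ |\nu|=r}\zeta(\mu\nu)\,a_\nu S_\mu S_{\bar\nu}^*,\qquad\|W_r(\zeta)\|\le\delta^{r/2}\|\zeta\|.\tag{3.3}$$
The bound holds because the rows $(S_\mu)_{|\mu|=j}$ are contractions. Note that $W_0(\zeta)=S(\zeta)$. Below, $\binom mr$ denotes the Gaussian binomial coefficient in base $q^2$. It lies in $[1,C]$ and converges as $m\to\infty$ for fixed $r$.

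**Lemma 3.2.** *Let $\zeta,\zeta'\in H_m$ be finitely supported.*

(a) *If $\epsilon$ contains $r$ letters $R$, then $W_\epsilon(\zeta)=(-\tau q)^{\mathrm{inv}(\epsilon)}W_r(\zeta)$, where $\mathrm{inv}$ counts the pairs in which an $R$ precedes an $S$. Moreover*
$$Y(\zeta,\zeta')=\sum_{r=0}^m\tau^r\binom mrW_r(\zeta)W_r'(\zeta').$$

(b) *For $r<m$,*
$$S_e^*W_r(\zeta)=W_r(\partial_e\zeta)+a_{\bar e}^{-1}(-\tau q)^{m-r}S_{\bar e}W_{r+1}(\zeta).$$

(c) *Let $\kappa$, of length at most $m$, be a product of vectors that each have norm at most $1$, length between $1$ and $L$, and a fixed origin. Then*
$$\|S(\kappa)^*S(\zeta)-S(\partial_\kappa\zeta)\|\le Cq^{m-|\kappa|}\|\zeta\|.$$

(d) *If $Z$ acts on the first leg, then*
$$\sum_{|\nu|=m,\ t(\nu)=y}q^ma_\nu^{-2}\,Y(\zeta,\nu)^*Z\,Y(\zeta,\nu)=\sum_rq^r\binom mrW_r(\zeta)^*Z\,W_r(\zeta)\,1_y'.$$
*If $\zeta$ is a unit vector ending at $x$, then $\sum_rq^r\binom mr|W_r(\zeta)|^2=1_x$.*

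*Proof.* (a) Move each $R$ to the right using (3.2). The extra terms apply some $\cap_i$ to $\zeta$, so they vanish. Then expand $Y(\zeta,\zeta')$, and use that the sum of $q^{2\,\mathrm{inv}(\epsilon)}$ over words with $r$ letters $R$ is $\binom mr$.

(b) Write $S_e^*=a_{\bar e}^{-1}R_{\bar e}$. Apply (3.2) once, and then (a).

(c) For an edge $\kappa$, this is (b) with $r=0$ together with (3.3). The case of one factor follows, since it involves boundedly many paths. For a product, remove one factor at a time. Each $S(\cdot)^*$ and $\partial_{(\cdot)}$ involved is a contraction, and the errors form a geometric series.

(d) By (3.1) and (3.2), the sum $\sum_{t(f)=y}qa_f^{-2}\,\epsilon_f^*\tilde\epsilon_f$ equals $1_y$ if $\epsilon=\tilde\epsilon=S$, equals $q1_y$ if $\epsilon=\tilde\epsilon=R$, and vanishes otherwise. Expand $Y(\zeta,\nu)$, sum successively over the edges of $\nu$ starting with the first, and use (a).

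Iterating the last relation of (3.1) gives $\sum_\epsilon q^{\#R(\epsilon)}|W_\epsilon(\zeta)|^2=1_x$. By (a) this is the final identity. ∎

## 4. Estimates for alternating products

Put $P=\sum_eS_eS_e^*$, summed over the edges with label in $K$. Then $0\le P\le1$, and its restriction to $\mathcal K_0$ lies in $\mathcal C$.

**Lemma 4.1.** *Let $\zeta$ be an alternating product of length $m$ at $x\in X_0$. The following hold with constants independent of $\zeta$ and $x$.*

(a) *$\|W_r(\zeta)\|\le C$, and $W_r(\zeta)^*=\pm W_{m-r}(\bar\zeta)$, where $\bar\zeta$ is the reversed product and the sign depends only on $m,r$.*

(b) *Let $r\ge1$. If $\zeta$ ends in $\xi$, then $|W_r(\zeta)|^2\le CP$. Otherwise $|W_r(\zeta)|^2\le C(1-P)$.*

(c) *If $\zeta$ ends in $\xi$, then $|S(\zeta)|^2\ge c\,1_x$.*

*Proof.* (a) The adjoint formula follows from (3.3), because $a_\mu a_\nu=\tau^{m/2}$ when $\mu\nu$ is neutral. Write $\zeta=\zeta_1\beta\zeta_2$, where the change from $S$ to $R$ occurs in the block $\beta$. Then
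$$W_r(\zeta)=\pm S(\zeta_1)W_{r_0}(\beta)S(\bar\zeta_2)^*,\qquad r_0\le L.$$
Now use (3.3).

(b) Let $\beta$ be the last block. By (a), $W_r(\zeta)=Z\,W_{\min(r,L)}(\beta)$ with $\|Z\|\le C$. The second factor is a sum of boundedly many terms $Z_eS_e^*$, where $\|Z_e\|\le C$ and $e$ is a first edge of $\beta$. Apply Lemma 2.3(2).

(c) Put $M_j=\sum_{|\mu|=m-j}|S(\partial_\mu\zeta)|^2$. Then $M_0=1_x$ and $M_m=|S(\zeta)|^2$. By (3.1) and Lemma 3.2(a),
$$M_j-M_{j+1}=q\sum_{|\mu|=m-j-1}\Big|\sum_eR_eS(\partial_{\mu e}\zeta)\Big|^2=q^{2j+1}\sum_{|\mu|=m-j-1}|W_1(\partial_\mu\zeta)|^2.$$
The last sum decreases with $j$, since $W_1(\kappa)=\sum_eS_eW_1(\partial_e\kappa)$ for $|\kappa|\geq2$ and the row $(S_e)$ is a contraction. Therefore
$$M_m\ge M_j-\frac{M_j-M_{j+1}}{1-q^2}.$$
Let $\theta_j=q\sum a_e^2$, summed over the edges that occur at position $m-j$ in the support of $\zeta$. The middle expression above gives $M_j-M_{j+1}\le\theta_jM_j$. So it suffices to find $j\in\{0,1\}$ with $M_j\ge c1_x$ and $\theta_j<1-q^2$, uniformly in $x$.

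In case (O) only one last edge occurs. Lemma 2.1 lets us take $j=0$.

In case (S1),
$$M_1=\tfrac12\sum_{i=1,2}S_{\bar e_i}^*S_{\bar e_i}=1_*-\tfrac{q\delta}2\sum_{i=1,2}S_{e_i}S_{e_i}^*\ge\tfrac{1-q^2}2\,1_*.$$
Also $\theta_1=2q^2/(1+q^2)<1-q^2$, because $\delta^2\ge5$ gives $q^2\le(3-\sqrt5)/2<\sqrt2-1$.

In case (S2) all paths end in $e_2\bar e_1$. So $\theta_0=qa_{e_1}^{-2}<1$, $M_1\ge(1-\theta_0)1_*$ and $\theta_1=qa_{e_2}^2$. It remains to check that
$$\min(a_{e_1}^{-2},a_{e_2}^2)<q^{-1}-q=\sqrt{\delta^2-4}.$$
The left side is at most $1$, and the right side is at least $1$. If the left side equals $1$, then $a_{e_1}=a_{e_2}=1$. This forces $\delta\ge2+1/\delta$, hence $\delta^2>5$. ∎

## 5. A limit theorem

For a binary word $g=g_1\cdots g_l$, let $\bar g$ be its reverse. Define the fields
$$\chi_g=\xi\eta_{g_1}\cdots\xi\eta_{g_l},\qquad\zeta_g=\chi_g\xi.$$
The length of $\zeta_g$ is $m=(2l+1)L$. Put
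$$Y_g=Y(\zeta_g,\zeta_g)=\sum_{r=0}^mY_{g,r},\qquad Y_{g,r}=\tau^r\binom mrW_r(\zeta_g)W_r'(\zeta_g),$$
$$T_g=\sum_{r<m/2}Y_{g,r}+\tfrac12Y_{g,m/2}.$$
These elements of $\mathcal C$ commute with $D$. By Lemma 4.1(a), $\|Y_{g,r}\|\le C$ and $Y_{g,r}^*=Y_{\bar g,m-r}$. Together with (2.3), this gives
$$T_g+T_{\bar g}^*=Y_g\in A_0,\qquad Y_g^*=Y_{\bar g},\qquad E(|Y_g|^2)=\frac{q^{-m}}{[m+1]}\xrightarrow[m\to\infty]{}1-q^2.\tag{5.1}$$

If $\sigma$ is the suffix of $g$ of length $j$ and $r\ge(2j+1)L$, the factorization in Lemma 4.1(a) gives $|Y_{g,r}|^2\le C\,S(\zeta_{\bar\sigma})S(\zeta_{\bar\sigma})^*$. The vectors $\zeta_\sigma$ with $|\sigma|=j$ are orthonormal, so $\sum_\sigma S(\zeta_\sigma)S(\zeta_\sigma)^*\le1$. Hence, if $\mathrm{Av}$ is an average over words of equal length whose last $k$ letters are uniformly distributed,
$$\big\|\mathrm{Av}\,|Y_{g,r}|^2\big\|^{1/2}\le C\big(2^{-r/4L}+2^{-k/2}\big).\tag{5.2}$$

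We now choose the words. Fix $n\ge1$. For $2^k\ge n^2$, choose an injection
$$\mathrm{code}:\big(\{0,1\}^k\times\{1,\dots,n\}\big)^2\to\{0,1\}^{3k}.$$
Define
$$f(\alpha,i,\beta,j)=\alpha\;0^k10^k\;\mathrm{code}(\alpha,i,\beta,j)\;0^{k^2},$$
$$G_{ij}^k=\big\{f(\alpha,i,\beta,j)\,\overline{f(\beta,j,\alpha,i)}:\alpha,\beta\in\{0,1\}^k\big\}.$$
These sets are disjoint and have $4^k$ elements each. Reversal maps $G_{ij}^k$ onto $G_{ji}^k$. Within each set, the first $k$ and last $k$ letters are independent and uniformly distributed. The corresponding $\zeta_g$ have a common length $m_k=O(k^2)$. Put
$$T_{ij}^k=2^{-k}\sum_{g\in G_{ij}^k}T_g,\qquad\Phi_k(z)=4^{-k}\sum_{g\in G_{11}^k}Y_g^*zY_g .$$
By (5.1),
$$T_{ij}^k+(T_{ji}^k)^*\in A_0.\tag{5.3}$$

**Proposition 5.1.** *There are a positive $b\in A_0$ and a unital positive map $\psi:\mathcal C\to D$, independent of $n$, such that in norm, for all $z\in\mathcal C$,*
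$$\Phi_k(z)\to\psi(z)b,\qquad(T_{ij}^k)^*z\,T_{i'j'}^k\to\delta_{ii'}\delta_{jj'}\,\psi(z)b.$$
*Moreover $\psi(P)=1$, and $(1-q^2)\psi(z)=E(zb)$ for $z\in A$.*

*Proof.* Let $\mathrm{Av}$ be the average over one set $G_{ij}^k$. Give families $(Z_g)$ the column norm $\|\mathrm{Av}\,|Z_g|^2\|^{1/2}$.

**Step 1: the element $b$.** Put $Y_g^\rho=\sum_{r\le\rho}Y_{g,r}$. By (5.2) and $m_k2^{-k/2}\to0$, the families $(Y_g)$, $(T_g)$ and $(Y_g^\rho)$ have uniformly bounded column norms. Moreover, for $Z_g=Y_g$ or $Z_g=T_g$,
$$\limsup_k\big\|\mathrm{Av}\,|Z_g-Y_g^\rho|^2\big\|^{1/2}\le C2^{-\rho/4L}.\tag{5.4}$$

Fix $\rho$. Write $g=g'\sigma$ and $\sigma=\sigma'\sigma''$, where $|\sigma|=l$ and $|\sigma''|=\rho$. For $r\le\rho$ we have $W_r(\zeta_g)=S(\chi_{g'}\chi_{\sigma'})W_r(\zeta_{\sigma''})$. Lemma 3.2(c) gives
$$|S(\chi_{g'}\chi_{\sigma'})|^2=|S(\chi_{\sigma'})|^2+O(q^{l-\rho}).$$
Since the binomial coefficients converge, $|Y_g^\rho|^2-|Y_\sigma^\rho|^2\to0$ as $l\to\infty$, uniformly in $g$.

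Thus for each $\varepsilon>0$ there are $\rho,l$, independent of $n,i,j$, with the following property. For all large $k$ and all contractions $d_g\in D$,
$$\big\|\mathrm{Av}\,d_g\big(|Z_g|^2-|Y_{\sigma(g)}^\rho|^2\big)\big\|\le\varepsilon,$$
where $\sigma(g)$ is the suffix of length $l$.

Taking $d_g=1$ shows that $\mathrm{Av}\,|Y_g|^2$ is Cauchy in $k$. Its limit $b\in A_0$ is independent of $n,i,j$, and $E(b)=1-q^2$ by (5.1). If $d_g$ is a fixed function of a fixed number of initial letters, the independence of the two ends gives
$$\mathrm{Av}\,d_g|T_g|^2\to(\mathrm{Av}\,d_g)\,b.\tag{5.5}$$

**Step 2: orthogonality on one leg.** Let $g,g'\in\bigcup_{i,j}G_{ij}^k$ have first halves $f=v0^{k^2}$ and $f'=v'0^{k^2}$. Let $\mu,\nu$ be paths of fixed lengths. For large $k$, Lemma 3.2(c) gives, uniformly in the vertices and words,
$$S(\chi_f)^*S_\mu S_\nu^*S(\chi_{f'})=S(\chi_{0^{k^2}})^*\,S(\partial_\kappa\partial_\nu\chi_{f'})+O(q^{k^2}),\qquad\kappa=\partial_\mu\chi_v.$$
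Here we first absorbed $S_\mu$ and $S_\nu^*$, and then $S(\kappa)^*$. Put $\Delta=|\mu|-|\nu|$. The vector $\partial_\kappa\partial_\nu\chi_{f'}$ compares $\chi_v$ with a copy of $\chi_{f'}$ shifted by $\Delta$. It vanishes in each of the following cases.

* If $L\nmid\Delta$, the overlapping stretches $\chi_{0^k}$ have their backtracks at different positions, by Lemma 2.3(3). So the supports are incompatible.
* If $\Delta/L$ is odd, a block $\xi$ faces a block $\eta_0$.
* If $\Delta/L$ is even and nonzero, the block $\eta_1$ coming from $0^k10^k$ faces a block $\eta_0$.
* If $\Delta=0$ and $g\ne g'$, the codes differ, so somewhere $\eta_0$ faces $\eta_1$.

Facing blocks based at different vertices are also orthogonal.

In the remaining case, $\Delta=0$ and $g=g'$, the vector is $\langle\partial_\mu\chi_v,\partial_\nu\chi_v\rangle\chi_{0^{k^2}}$. This scalar vanishes unless $o(\mu)=o(\nu)$. It depends only on the first $|\mu|$ letters of $g$. For fixed label words it is continuous in $o(\mu)$, being a finite sum of products of coefficients of the blocks.

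Taking $|\mu|=|\nu|=0$ also shows that $|S(\chi_f)|^2=|S(\chi_{0^{k^2}})|^2+O(q^{k^2})$.

**Step 3: both legs.** Every term of $T_g$ begins with the creation of $\chi_f$ on both legs. So $T_g=S(\chi_f)S'(\chi_f)\tilde T_g$, where $\|\tilde T_g\|\le Cm_k$ and $\tilde T_g$ commutes with $D$.

Let $z$ be a monomial. It moves vertex components injectively, so norms can be estimated one component at a time. Step 2, applied to both legs, gives
$$\big\|T_g^*zT_{g'}-\delta_{gg'}\,d_g|T_g|^2\big\|\le C_z\,m_k^2q^{k^2}.$$
Here $d_g\in D$ depends only on $z$ and on a fixed number of initial letters of $g$.

The total error in $(T_{ij}^k)^*zT_{i'j'}^k$ is at most $C_z4^km_k^2q^{k^2}$, which tends to $0$. So (5.5) proves the second limit in the proposition for monomials, with $\psi(z)=\mathrm{Av}\,d_g$. By (5.4), $(Y_g-T_g)$ tends to zero in column norm, so the first limit follows as well.

The case $z=1$ shows that the maps $\Phi_k$ and the operators $T_{ij}^k$ are uniformly bounded. The formula
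$$\psi(z)=(1-q^2)^{-1}E\big(\lim_k\Phi_k(z)\big)$$
shows that $\psi$ is well defined and extends to a unital positive map on $\mathcal C$. Both limits extend by density.

For $z=P$ we have $d_g=1$, since $\chi_v$ starts with $\xi$. For $z\in A$, Lemma 2.2 and the invariance of $G_{11}^k$ under reversal give
$$E(\Phi_k(z))=E(z\,\mathrm{Av}\,Y_gY_g^*)=E(z\Phi_k(1))\to E(zb).\qquad∎$$

## 6. The element $b$ is full in $A_0$

**Proposition 6.1.** *There are $c_1,\dots,c_n\in A_0$ with $\sum_jc_j^*bc_j=1$.*

*Proof.* **Step 1: a lower bound for $b$.** We claim that there are $c_0,C_0>0$ with
$$b\ge c_0-C_0P.\tag{6.1}$$
By Lemma 4.1(c), $\|Y_{g,0}\upsilon\|\ge c\|\upsilon\|$ for all $\upsilon\in\mathcal K_0$. Choose $\rho$ so that the right side of (5.4) is at most $c/2$. Lemma 4.1(b) and the triangle inequality in the column norm give
$$\|b^{1/2}\upsilon\|\ge\tfrac c2\|\upsilon\|-C\rho\,\|P^{1/2}\upsilon\|.$$
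This implies (6.1).

**Step 2: fullness in $A$.** Let $\vartheta=\eta_0\xi\eta_0\cdots\xi\eta_0$ have length $m$. For edges $e$ with label in $K$ we have $\partial_e\vartheta=0$. So Lemmas 3.2(b) and 4.1(a) give $\|P^{1/2}W_r(\vartheta)\|\le Cq^{m-r}$.

Let $J$ range over the label words of paths of length $m$ ending in $X_0$. Since $m$ is even, these paths also start in $X_0$. Put $z_J=q^{m/2}Y(\vartheta,a^{-1}J)\in A$. By Lemma 3.2(d),
$$\sum_Jz_J^*z_J=1,\qquad\Big\|\sum_Jz_J^*Pz_J\Big\|\le C\sum_{r=0}^mq^rq^{2(m-r)}\le Cq^m.$$
By (6.1), we may fix $m$ so large that
$$\sum_Jz_J^*bz_J\ge c_0/2.\tag{6.2}$$

**Step 3: compensating elements.** The $z_J$ need not lie in $A_0$, and we now correct for this. Let $\mathcal N_J$ be the set of label words $I$ of length $m$ such that $IJ$ is neutral. We claim that
$$\sum_{I\in\mathcal N_J}|S'(I)|^2\ \text{ is invertible in }\mathcal C.\tag{6.3}$$
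By (3.1), $|S_e|^2\ge(1-qa_e^2)1_{t(e)}$. In case (O), Lemma 2.1 shows that the term $I=\bar J$ is already invertible.

In case (S), split $J$ into loops $e\bar f$ at $*$. It suffices to treat one such loop, since the lower bounds multiply. If $e\ne f$, the leaf has degree at least two, and $S_fS_{\bar e}$ is bounded below by Lemma 2.1. If $e=f$, Lemma 2.1 and (3.2) give
$$\sum_{o(e')=*}|S_{e'}S_{\bar e'}|^2\ge c\sum_{o(e')=*}|S_{\bar e'}|^2\ge c'1_*.$$
This proves (6.3).

Put $y_I=Y(\vartheta,I)\in A$ and $y_I^0=S(\vartheta)S'(I)\in\mathcal C$. Each of the positive operators
$$|y_I-y_I^0|^2,\qquad(y_I^0)^*Py_I^0,\qquad|S'(I)|^2-|y_I^0|^2$$
is dominated by a multiple of $\sum_{r\ge1}|W_r(\vartheta)|^2$. This follows from parts (a), (b) and (d) of Lemma 3.2, respectively. Since $\vartheta$ ends in $\eta_0$, Lemma 4.1(b) bounds that sum by a multiple of $1-P$. As $\psi(P)=1$, the map $\psi$ vanishes on all three operators.

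Apply Cauchy–Schwarz to the states obtained by evaluating $\psi$ at points. With (6.1), this gives
$$\psi(y_I^*by_I)=\psi\big((y_I^0)^*by_I^0\big)\ge c_0\,\psi(|S'(I)|^2).$$
By (6.3), the elements $b_J=\sum_{I\in\mathcal N_J}y_I^*by_I$ therefore satisfy $\psi(b_J)\ge\varepsilon$ for some $\varepsilon>0$.

**Step 4: fullness in $A_0$.** For $I\in\mathcal N_J$, the product $y_IY_gz_J$ involves only neutral paths on both legs. So it lies in $A_0$. Hence $\sum_Jz_J^*\Phi_k(b_J)z_J$ is a finite sum of terms $a^*ba$ with $a\in A_0$. By Proposition 5.1 and (6.2), it converges to
$$\sum_Jz_J^*\psi(b_J)\,b\,z_J\ge\varepsilon c_0/2.$$
For large $k$ this finite sum is invertible. Multiplying on both sides by its inverse square root finishes the proof. ∎

## 7. Proofs of the theorems

### Proof of Theorem C

Take $c_1,\dots,c_n$ from Proposition 6.1, and use this $n$ in §5. Put
$$T_k=(1-q^2)^{1/2}\sum_{i,j}c_i^*\,T_{ij}^k\,c_j.$$
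By (5.3), $T_k+T_k^*\in A_0$. For $z\in A$, Proposition 5.1 and Lemma 2.2 give
$$T_k^*zT_k\to(1-q^2)\sum_{i,j}c_j^*\,\psi(c_izc_i^*)\,b\,c_j=\sum_iE(c_izc_i^*b)=E\Big(z\sum_ic_i^*bc_i\Big)=E(z).\qquad∎$$

### Averaging and the proof of Theorem B

In $\mathcal C^\omega$, the element $T=(T_k)$ is an isometry with $T^*zT=E(z)$ for $z\in A$, and $\mathbf s=T+T^*$ lies in $A_0^\omega$. Put $p=1-TT^*$, and let $\mathrm{sc}$ be the semicircle law on $[-2,2]$. The identity
$$p\,f(\mathbf s)\,p=\Big(\int f\,d\,\mathrm{sc}\Big)p$$
holds in the Toeplitz algebra, hence for every isometry.

Let $w=f_0(\mathbf s)$, where $f_0(t)=\exp\big(2\pi i\,\mathrm{sc}(-\infty,t]\big)$. Then $pw^jp=0$ for $j\ne0$, so the projections $w^jpw^{-j}$ are pairwise orthogonal. If $T^*ZT=0$, then $Z=pZ+(1-p)Zp$. Orthogonality gives the Powers estimate
$$\Big\|\frac1l\sum_{j=1}^lw^jZw^{-j}\Big\|\le\frac{2\|Z\|}{\sqrt l}.\tag{7.1}$$
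Apply this to $Z=z-E(z)$. The unitary $w$ is represented by the unitaries $f_0(T_k+T_k^*)\in A_0$, which commute with $D$. So in both cases (O) and (S),
$$E(z)\in\overline{\mathrm{conv}}\{w'zw'^*:w'\in A_0\text{ unitary}\}.\tag{7.2}$$

Now consider case (O). By (7.2), every closed ideal $\mathcal I$ contains $E(\mathcal I)$. Since $E$ is faithful, $\mathcal I\neq0$ implies $\mathcal I\cap D\ne0$. Also by (7.2), the centre lies in $D$. For $d\in D$,
$$E(v_{ij}\,d\,v_{ij}^*)=(\gamma_i,\gamma_j)(d)\;\delta^{-1}s(a_j^2).$$
Hence $\mathcal I\cap D$ is $\Gamma_\nabla$-invariant, and $d$ is central exactly when it is invariant. In particular, minimality implies simplicity.

Conversely, let $Z\subset X\times X$ be a nonempty proper closed invariant set. Then $\bigoplus_{(x,y)\in Z}1_{xy}\mathcal H$ carries a nonzero representation of $A$ that is not faithful on $D$. ∎

### Proof of Theorem A

Now $D=\mathbb C$ and $E=h$. By (2.4), each nonzero $u_{\mu\nu}\in A$ is an eigenvector of the modular operator $\Delta_h$, with eigenvalue $a_\mu^2a_\nu^2$. So the modular group fixes $A_0$.

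**(1)** Simplicity follows from (7.2) and faithfulness of $h$. A KMS state is invariant under conjugation by unitaries of $A_0$. By (7.2), it equals $h$.

**(2)** The universal C\*-algebra generated by $A$ and an isometry with $T^*zT=h(z)$ is the reduced free product of $(A,h)$ and the Toeplitz algebra with its vacuum state; see [BO, Theorem 4.6.6 and Example 4.6.11] and [Oz, §5]. Reduced free products respect state-preserving inclusions [BO, Corollary 4.8.4]. We therefore obtain a \*-homomorphism
$$\pi:(A,h)*(C[-2,2],\mathrm{sc})\to A^\omega$$
that is diagonal on $A$ and sends $f$ to $f(\mathbf s)$. We check that it preserves the states.

For centred $z\in A$ and centred $f$, we have $z(1-p)=pz(1-p)$ and $f(\mathbf s)p=(1-p)f(\mathbf s)p$. So $T^*ZT=0$ for every product
$$Z=z_1f_1(\mathbf s)z_2\cdots f_{l-1}(\mathbf s)z_l$$
of centred elements. The state $h^\omega$ is invariant under conjugation by $w$. Thus (7.1) gives $h^\omega(f(\mathbf s)Zf'(\mathbf s))=0$ for all $f,f'$.

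It remains to treat a single centred $f$. Choose a nonscalar unitary $w'\in A_0$, so that $|h(w')|<1$. Splitting $w'$ into its scalar and centred parts gives
$$h^\omega(f(\mathbf s))=h^\omega(w'f(\mathbf s)w'^*)=|h(w')|^2\,h^\omega(f(\mathbf s)).$$
Hence $h^\omega(f(\mathbf s))=0$.

So $\pi$ preserves the states. It is injective because the free product state has a faithful GNS representation. By [Ro, Theorem 2.6], such an embedding, with any nontrivial second free factor, implies selflessness. By [Ro, Theorem 3.1], a selfless algebra with faithful state has stable rank one and strict comparison if the state is tracial, and is purely infinite otherwise.

**(3)** Let $\mathcal M=L^\infty(\mathbb G)$, with cyclic vector $\Omega$ and modular conjugation $\mathsf J$. If $z'\in A_0'\cap\mathcal M$, the functional $h(z'\,\cdot)$ is invariant under conjugation by unitaries of $A_0$. By (7.2), $h(z'z)=h(z')h(z)$ for all $z\in A$, so $z'$ is scalar. Thus the centralizer $\mathcal M^h\supset A_0$ has trivial relative commutant. In particular, $\mathcal M$ and $\mathcal M^h$ are factors.

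For fullness we use the Akemann–Ostrand property: multiplication $A\odot\mathsf JA\mathsf J\to B(L^2)/\mathbb K(L^2)$ is continuous for the minimal tensor norm. It holds for all our quantum groups, by [VV, §4] and [Is, Theorem C].

Put $Z_l=2^{-l}\sum_{|g|=l}Y_g\otimes\mathsf JY_g\mathsf J$ and $m=(2l+1)L$. Represent the first factor on $\mathcal K_0$ and expand $Y_g=\sum_rY_{g,r}$ there. For $r\ge m/2$, use Cauchy–Schwarz, (5.2) and $\|Y_g\|\le Cm$. For $r<m/2$, take adjoints first. This gives
$$\|Z_l\|_{\min}\le Cm^22^{-l/4}\to0.$$
On the other hand, $Y_g\in\mathcal M^h$, so (5.1) gives
$$2^{-l}\sum_{|g|=l}\langle Y_g\mathsf JY_g\mathsf J\Omega,\Omega\rangle=2^{-l}\sum_{|g|=l}h(Y_gY_g^*)\to1-q^2.$$
Thus multiplication into $B(L^2)$ is not continuous for the minimal norm, and the factor $\mathcal M$ is not injective.

Comparing with the Akemann–Ostrand property, $C^*(A,\mathsf JA\mathsf J)$ contains a nonzero compact operator. This algebra is irreducible, so it contains the projection onto $\mathbb C\Omega$. A bounded centralizing sequence $(z_k)$ in $\mathcal M$ asymptotically commutes, in the strong topology, with every element of $C^*(A,\mathsf JA\mathsf J)$. Applying this to that projection gives $\|z_k\Omega-h(z_k)\Omega\|\to0$, and likewise for $z_k^*$. Hence $\mathcal M$ is full.

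**(4)** Since $\mathcal M^h$ is a factor, Connes' invariant is $S(\mathcal M)=\mathrm{Sp}\,\Delta_h$, and its nonzero part is a closed group [Co]. All eigenvalues $a_\mu^2a_\nu^2$ lie in $\Lambda$, and the corresponding eigenvectors are total.

Each generator of $\Lambda$ is an eigenvalue. In case (O), use $u_{ef}$. In case (S), use $u(e\bar f,[e,f])$ for distinct parallel edges $e,f$ leaving $*$, which is nonzero by (2.3). So $S(\mathcal M)\setminus\{0\}=\Lambda$.

If $\Lambda=\{1\}$, then $h$ is a trace and the infinite-dimensional factor $\mathcal M$ has type $\mathrm{II}_1$. Otherwise $S(\mathcal M)$ gives the stated type. ∎
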